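\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{\mathbf P}
\newcommand{\AAA}{\mathbf A}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\GG}{\mathbf G}
\newcommand{\oh}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}

\title[Intersections of quadrics]{Stable irrationality of\\ intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general intersection of $r$ quadrics of dimension $n$,
with $4\le n\le 2r-2$, has no decomposition of the diagonal, in every
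characteristic other than two. In particular, it is neither stably nor
retract rational. Earlier results reached Fano index three, whereas here the
index can be as large as $r-1$. As an application, we obtain in every even
dimension $n\ge4$ a connected family of smooth Fano complete intersections
with both rational and stably irrational members.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The specialization method of Voisin \cite{V} and of Colliot-Th\'el\`ene and
Pirutka \cite{CTP} has transformed the rationality problem for complete
intersections. It shows that a very general member of a family is not stably
rational once a suitable obstruction has been found on one singular member.
Schreieder \cite{S} used unramified symbols of high degree as obstructions,
and obtained a logarithmic degree bound for hypersurfaces. Recently, very
general hypersurfaces were shown to be stably irrational in all dimensions,
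by Hotchkiss \cite{H} for degree at least five, and by B\"ohning, Graf von
Bothmer, Pirutka and Zhang \cite{BBPZ} for degree four.

Intersections of quadrics behave differently. A smooth $n$-dimensional
intersection $X\subseteq\PP^{n+r}$ of $r$ quadrics is Fano when $n\ge r$, and
its index is then $n-r+1$. If $n\ge\binom{r+1}{2}-1$, then $X$ contains a
linear space of dimension $r-1$ (see \cite{DM}), and for general $X$ the
projection from such a space is birational. The problem is therefore to
decide how far into the Fano range irrationality persists.

Over the complex numbers the following is known. Intersections of three
quadrics in $\PP^6$ are irrational \cite{B}, and very general ones are stably
irrational \cite{HT}. Hassett, Pirutka and Tschinkel \cite{HPT2} proved
stable irrationality for a very general intersection of three quadrics in
$\PP^7$. Nicaise and Ottem \cite{NO} deduced it for all $r\ge3$ and
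$3\le n\le r+1$. Ottem \cite{O} has since treated sixfolds cut out by four
quadrics. The induction in \cite{NO} gains one dimension for each new
quadric, so even when started from these sixfolds it stops at $n=r+2$, that
is, at index three.

\bigskip

In this paper we gain two dimensions for each new quadric.

\begin{thmA}
Let $k$ be an algebraically closed field of characteristic different from
$2$, and let $4\le n\le 2r-2$. Let $X\subseteq\PP^{n+r}_k$ be a very general
intersection of $r$ quadrics. Then no odd multiple of the diagonal of $X$
admits a decomposition. In particular, $X$ is neither stably rational nor
retract rational.
\end{thmA}

The bound $2r-2$ exceeds $r+2$ for all $r\ge5$; the first case beyond the
earlier range is that of five quadrics in $\PP^{13}$. The dimension $2r-2$ is
large enough for a smooth $X$ to contain a linear space of dimension $r-1$.
This leads to the following extension of \cite{HPT2} from fourfolds to all
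higher even dimensions.

\begin{thmB}
Let $k$ be as above, let $r\ge3$, and consider intersections
$X\subseteq\PP^{3r-2}_k$ of $r$ quadrics.
\begin{enumerate}
\item[i)] A very general $X$ containing a linear space of dimension $r-2$ is
smooth, and is neither stably nor retract rational.
\item[ii)] A general $X$ containing a linear space of dimension $r-1$ is
smooth and rational.
\end{enumerate}
Hence, in every even dimension $n\ge4$, rationality and stable rationality
fail to be deformation invariants of smooth complex Fano complete
intersections.
\end{thmB}

We do not settle the remaining range $2r-1\le n\le\binom{r+1}{2}-2$, which is
non-empty for $r\ge4$.

The proof starts from the quadric surface bundle of Hassett, Pirutka and
Tschinkel \cite{HPT1} and its unramified quaternion class. Each further
quadric brings three new variables, and one of them is appended to the
symbol. The main point is that the longer symbol vanishes at every valuation
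centered outside a certain smooth affine open set. The use of Pfister forms
to produce unramified symbols goes back to Colliot-Th\'el\`ene and Ojanguren
\cite{CTO}. The degeneration argument, including the use of alterations and
of a second degeneration to prove that the symbol is non-zero, is
Schreieder's \cite{S}. We run it on an open subset of the special fiber, as
Lange and Schreieder do in \cite{LS}. The closest recent constructions are
those of \cite{O,H,BBPZ}; we use none of their results.

Section~\ref{sec:obstruction} sets up the obstruction. In
Section~\ref{sec:special} we write down a special intersection of quadrics
and show that it carries such an obstruction. The theorems are deduced in
Section~\ref{sec:general}.

\bigskip

\noindent{\bf Preliminaries.}
Let $K$ be a field of characteristic different from $2$ in which $-1$ is a
square. To $u_1,\ldots,u_d\in K^*$ one attaches the symbol
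$(u_1,\ldots,u_d)\in H^d(K,\ZZ/2)$ and the Pfister form
\[
\pf{u_1,\ldots,u_d}=\langle1,u_1\rangle\otimes\cdots\otimes\langle1,u_d\rangle .
\]
The first result we need is standard; see \cite[Theorems 2.2 and 2.3]{S}.

\medskip

\noindent{\bf Theorem.} (Subform theorem)
{\em Suppose that $\alpha=(u_1,\ldots,u_d)$ is non-zero. Then
$\pf{u_1,\ldots,u_d}$ is anisotropic. If $q$ is a non-degenerate quadratic
form of rank at least $3$, and $\alpha$ vanishes over the function field of
the projective quadric $q=0$, then $q$ is similar to a subform of
$\pf{u_1,\ldots,u_d}$.}

\medskip

In positive characteristic, the next result replaces resolution of
singularities; see \cite[Theorem 2.1]{IT}.

\medskip

\noindent{\bf Theorem.} (Gabber)
{\em Let $Y$ be a projective variety over an algebraically closed field of
characteristic different from $2$, and let $U\subseteq Y$ be a dense open
subset. There is a smooth projective variety $Y'$ and a generically finite
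morphism $\tau\colon Y'\to Y$ of odd degree such that
$Y'\setminus\tau^{-1}(U)$ is a divisor with simple normal crossings.}

\medskip

Let $Y$ be a smooth variety over a field $k$. By the theory of Bloch and Ogus
\cite{BO}, a class $\beta\in H^d(k(Y),\ZZ/2)$ with zero residue along every
prime divisor is a global section of the Zariski sheaf $\mathcal H^d(\ZZ/2)$.
It can therefore be evaluated at every point of $Y$. If it vanishes at the
generic point of a smooth subvariety, then it vanishes at all points of that
subvariety. For a field extension $K/k$ and a closed point $P\in Y_K$, let
$\langle P,\beta\rangle\in H^d(K,\ZZ/2)$ be the corestriction of the value of
$\beta$ at $P$.

\medskip

\noindent{\bf Theorem.} (Merkurjev \cite[\S2.4]{M})
{\em If $Y$ is smooth and proper, then $P\mapsto\langle P,\beta\rangle$
induces a homomorphism $\CH_0(Y_K)\to H^d(K,\ZZ/2)$.}

\bigskip

\noindent{\bf Notation.}
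Throughout, $k$ is algebraically closed of characteristic different from $2$,
and varieties are integral. We write $H^d(K)$ for $H^d(K,\ZZ/2)$. A
{\em valued field} is a field $L\supseteq k$ which is complete with respect to
a discrete valuation $v$ that is trivial on $k$. Its valuation ring is
$\oh_L$, and $v(0)=\infty$.

An intersection of quadrics is {\em very general} if the coefficients of its
equations are algebraically independent over the prime field. When the
quadrics are required to contain a linear space, we take this to be a
coordinate subspace and impose the same condition on the coefficients that
are not forced to vanish. Over $\CC$, either condition excludes a countable
union of proper closed subsets of the parameter space.

For a smooth projective variety $X$ of dimension $n$ over an algebraically
closed field, we say that $e\Delta_X$ {\em admits a decomposition} if
\[
e\Delta_X=z\times X+B\quad\text{in }\CH_n(X\times X),
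\]
where $z$ is a zero-cycle and $B$ is supported on $X\times D$ for a closed
subset $D\subsetneq X$. This property is unchanged by extension of the
algebraically closed ground field. If $X$ is retract rational, and in
particular if it is stably rational, then $\Delta_X$ admits a decomposition
\cite[Lemme 1.5]{CTP}.

\section{The obstruction}
\label{sec:obstruction}

In this section we prove two lemmas on symbols, and then state the
specialization method in the form in which it will be used.

\subsection{Symbols and valuations}

The first lemma says that the terms of an anisotropic diagonal form over a
valued field do not cancel.

\begin{lem}\label{lem:cancel}
Let $\langle c_1,\ldots,c_N\rangle$ be an anisotropic form over a valued field
$L$. Then for all $z_1,\ldots,z_N\in L$,
\[
v\Bigl(\sum_i c_iz_i^2\Bigr)=\min_i v(c_iz_i^2).
\]
\end{lem}

\begin{proof}
We may assume that the minimum is finite and is attained for $i=1$. Put
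$h=\sum c_iz_i^2$, and suppose that $v(h)>v(c_1z_1^2)$. By Hensel's lemma,
$1-h/(c_1z_1^2)=\lambda^2$ for some $\lambda\in L^*$. Then
$(\lambda z_1,z_2,\ldots,z_N)$ is a non-zero isotropic vector, a
contradiction.
\end{proof}

\begin{lem}\label{lem:generize}
Let $Z$ be a smooth variety over a field of characteristic different from
$2$, and let $u_1,\ldots,u_d$ be units on $Z$. If the symbol
$(u_1,\ldots,u_d)$ is non-zero over the residue field of some point of $Z$,
then it is non-zero over the function field of $Z$.
\end{lem}

\begin{proof}
Using a regular system of parameters at the point, we reduce by induction to
a discrete valuation ring $A$. Let $\kappa$ be its residue field, and let
$\hat K$ be the fraction field of its completion $\hat A$. The map
\begin{equation}\label{eq:inflation}
H^d(\kappa)\simeq H^d_{\text{\'et}}(\hat A,\ZZ/2)\longrightarrow H^d(\hat K)
\end{equation}
is injective. It takes the symbol of the reductions of the $u_i$ to the
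symbol of the $u_i$.
\end{proof}

\subsection{Specialization}

Let $U$ be a smooth quasi-projective variety over $k$, and let
$u_1,\ldots,u_d$ be units on $U$, with $d\ge1$. We call
$\alpha=(u_1,\ldots,u_d)$ an {\em obstruction symbol} if:
\begin{enumerate}
\item[i)] $\alpha\ne0$ in $H^d(k(U))$;
\item[ii)] for every valued field $L$, each point $P\in U(L)$ with
$\alpha(P)\ne0$ in $H^d(L)$ extends to a point of $U(\oh_L)$.
\end{enumerate}
The following is a variant of \cite[Proposition 3.1]{S}; compare also
\cite[Section 3]{LS}. We include the proof, since we make no assumption on
the special fiber outside $U$.

\begin{prop}\label{prop:specialize}
Let $Q_0,\ldots,Q_{r-1}$ be quadratic forms on $\PP^{n+r}_k$, with $n\ge1$.
Suppose that their zero scheme has an open subscheme $U$ which is a smooth
variety of dimension $n$ and carries an obstruction symbol. Let
$R_0,\ldots,R_{r-1}$ be quadratic forms over $k$ such that
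\[
X=\{Q_0+tR_0=\cdots=Q_{r-1}+tR_{r-1}=0\}
\]
is smooth of dimension $n$ over an algebraic closure of $k((t))$. Then no odd
multiple of $\Delta_X$ admits a decomposition.
\end{prop}

\begin{proof}
Suppose that $e\Delta_X=z\times X+B$, with $e$ odd and $B$ supported on
$X\times D$. This relation is defined over a finite extension of $k((t))$.
The valuation ring $A$ of that extension has residue field $k$. Consider the
subscheme of $\PP^{n+r}_A$ defined by the forms $Q_i+tR_i$, and let $\UU$ be
the open subscheme obtained by removing the complement of $U$ in the special
fiber. By the Jacobian criterion, $\UU$ is smooth over $A$.

Apply the specialization homomorphism \cite[\S20.3]{F}, which does not require
properness, to $\UU\times_A\UU$. The closure of $D$ meets $U$ in dimension
less than $n$. Restricting to the generic point of the second factor, we
therefore get
\begin{equation}\label{eq:delta}
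e\,\delta=(z_0)_K\quad\text{in }\CH_0(U_K).
\end{equation}
Here $K=k(U)$, $\delta$ is the $K$-point given by the diagonal, and $z_0$ is
a zero-cycle on $U$.

Let $Y$ be the closure of $U$ in $\PP^{n+r}_k$, and choose
$\tau\colon Y'\to Y$ as in Gabber's theorem. Put $U'=\tau^{-1}(U)$. Let
$\alpha$ be the obstruction symbol, and put
$\beta=\tau^*\alpha\in H^d(k(Y'))$. On $U'$ this is a symbol of units, so it
has no residues there. Let $E$ be a component of $Y'\setminus U'$, and let
$L$ be the completion of $k(Y')$ along $E$. The natural point of $U(L)$ is
centered on $Y\setminus U$, so it does not extend to $U(\oh_L)$. By condition
ii), $\beta$ vanishes in $H^d(L)$. Thus the residue of $\beta$ along $E$ is
zero, and by the injectivity of \eqref{eq:inflation}, so is its value at the
generic point of $E$. The components $E$ are smooth. It follows that $\beta$
is unramified on $Y'$ and vanishes at every point of $Y'\setminus U'$.

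As $U'$ and $U$ are smooth, we may pull back \eqref{eq:delta} to $U'_K$. The
morphism $\tau$ is flat over the generic point of $U$. Hence the pullback of
$\delta$ is the closed point $\delta'\in U'_K$, with residue field $k(Y')$,
given by the graph of $\tau$. The localization sequence now yields
\[
e\,\delta'=z'_K+z''\quad\text{in }\CH_0(Y'_K),
\]
where $z'$ is a zero-cycle on $Y'$ and $z''$ is supported on
$(Y'\setminus U')_K$.

Pair this relation with $\beta$. We have $\langle z'_K,\beta\rangle=0$
because $H^d(k)=0$. We have $\langle z'',\beta\rangle=0$ because $\beta$
vanishes at all points of $Y'\setminus U'$. On the other hand,
\[
\langle e\,\delta',\beta\rangle=e\,\tau_*\tau^*\alpha=e\deg(\tau)\,\alpha=\alpha .
\]
So $\alpha=0$ in $H^d(K)$, contrary to condition i).
\end{proof}

\section{A special intersection of quadrics}
\label{sec:special}

Fix integers $3\le s\le r$, and put $n=r+s-2$. As $s$ varies, $n$ runs from
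$r+1$ to $2r-2$. We shall construct $r$ quadrics in $\PP^{n+r}$ to which
Proposition~\ref{prop:specialize} applies.

\subsection{The equations}

Consider the projective space with the $2r+s$ homogeneous coordinates
\[
a_0,\ldots,a_{r-1},\qquad b_0,\ldots,b_{r-1},\qquad y_0,\ldots,y_{s-1},
\]
and identify $\PP^{n+r}$ with its hyperplane
\begin{equation}\label{eq:hyperplane}
a_0+\cdots+a_{r-1}=2(b_0+b_1+b_2).
\end{equation}
We set $y_j=0$ for $s\le j<r$. For $\eps\in k$, define
\begin{equation}\label{eq:quadrics}
\begin{split}
Q_0&=a_0b_0-y_0^2-b_1b_2\,,\\
Q_1&=a_1b_1-y_1^2-b_0b_2\,,\\
Q_2&=a_2b_2-y_2^2-b_0b_1-\eps\,b_0(b_3+\cdots+b_{r-1})\,,\\
Q_j&=a_jb_j-y_j^2-\eps\,b_0b_1\qquad(3\le j<r).
\end{split}
\end{equation}
Let $U_\eps$ be the open subscheme of their zero scheme in $\PP^{n+r}$ on
which $y_0b_0b_1\cdots b_{r-1}\ne0$. On $U_\eps$ we normalize $b_0=1$, but we
keep $b_0$ in the formulas for the sake of symmetry.

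On this open set the equation $Q_i=0$ can be solved for $a_i$. Substituting
in \eqref{eq:hyperplane} identifies $U_\eps$ with the locus $y_0\neq0$ in the
hypersurface of $\GG_m^{r-1}\times\AAA^s$ given by
\begin{equation}\label{eq:hypersurface}
c+\sum_{l=0}^{s-1}\frac{y_l^2}{b_l}
+\eps\sum_{j=3}^{r-1}\Bigl(\frac{b_0b_1}{b_j}+\frac{b_0b_j}{b_2}\Bigr)=0,
\end{equation}
where
\[
c=\frac{b_1b_2}{b_0}+\frac{b_0b_2}{b_1}+\frac{b_0b_1}{b_2}-2(b_0+b_1+b_2).
\]
The derivative of the left side of \eqref{eq:hypersurface} with respect to
$y_0$ is a unit on $U_\eps$. Since $s\ge3$, the fibers of the hypersurface
over $\GG_m^{r-1}$ are geometrically integral affine quadrics. Hence $U_\eps$
is a smooth variety of dimension $n$ for every $\eps$, including $\eps=0$.
For the same reasons, the $U_\eps$ form a smooth family with geometrically
integral fibers over the $\eps$-line.

\begin{thm}\label{thm:symbol}
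If $\eps$ is transcendental over the prime field, then
\[
\alpha=(b_1,\ldots,b_{r-1})
\]
is an obstruction symbol on $U_\eps$.
\end{thm}

The two conditions are checked in Lemmas~\ref{lem:boundary}
and~\ref{lem:nonzero}.

\subsection{The symbol at the boundary}

For $\{i,i',i''\}=\{0,1,2\}$, put
\[
w_i=\frac1{b_{i'}}+\frac1{b_{i''}}-\frac1{b_i}\,.
\]
Expanding the square gives $b_0b_1b_2w_i^2=c+4b_i$. So for each $i=0,1,2$,
equation \eqref{eq:hypersurface} can be written as
\begin{equation}\label{eq:three}
4b_i=b_0b_1b_2w_i^2+\sum_{l=0}^{s-1}\frac{y_l^2}{b_l}
+\sum_{j=3}^{r-1}\frac{\eps b_0b_1}{b_j}
+\sum_{j=3}^{r-1}\frac{\eps b_0b_j}{b_2}\,.
\end{equation}

\begin{lem}\label{lem:boundary}
Suppose that $\eps\ne0$. Let $L$ be a valued field, and let
$P\in U_\eps(L)$ be a point with $\alpha(P)\ne0$. Then
$P\in U_\eps(\oh_L)$.
\end{lem}

\begin{proof}
We write $b_i,y_l\in L$ for the coordinates of $P$. We must show that all the
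$b_i$ are units, that all the $y_l$ are integral, and that $y_0$ is a unit.

For $S\subseteq\{0,\ldots,r-1\}$, put $b_S=\prod_{i\in S}b_i$. Since $b_0=1$,
the diagonal entries of $\pf{b_1,\ldots,b_{r-1}}$ are the $b_S$ with $|S|$
odd, each occurring once. This form is anisotropic over $L$, because
$\alpha(P)\ne0$. Say that an element of $L$ has {\em type} $S$ if it equals
$b_Sz^2$ for some $z\in L$. Multiplication by an element of $k$ preserves
types. By Lemma~\ref{lem:cancel}, we have the following rule:
\begin{quote}
The valuation of a sum of terms whose types are distinct sets of odd
cardinality is the smallest of the valuations of the terms.
\end{quote}

The terms on the right side of \eqref{eq:three} have the types
\[
\{0,1,2\},\qquad\{l\},\qquad\{0,1,j\},\qquad\{0,2,j\},
\]
with $0\le l<s$ and $3\le j<r$. These are distinct. Hence every term on the
right side of \eqref{eq:three} has valuation at least $v(b_i)$.

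Let $M$ be the largest of $v(b_0),v(b_1),v(b_2)$, and choose
$i\in\{0,1,2\}$ with $v(b_i)=M$. The three terms of $w_i$ have the types
$\{0\}$, $\{1\}$, $\{2\}$, so $v(w_i)=-M$. The first term on the right side
of \eqref{eq:three} then gives
\[
v(b_0)+v(b_1)+v(b_2)-2M\ge M.
\]
Thus $v(b_0)=v(b_1)=v(b_2)=M$, and $M=0$ since $b_0=1$.

All terms on the right side of \eqref{eq:three} are therefore integral. For
$j\ge3$, the terms $\eps b_0b_1/b_j$ and $\eps b_0b_j/b_2$ show that
$v(b_j)\le0$ and $v(b_j)\ge0$. So every $b_j$ is a unit. The terms
$y_l^2/b_l$ then show that every $y_l$ is integral.

Finally, take $i=0$ in \eqref{eq:three} and solve for $y_0^2/b_0$. This
expresses $y_0^2/b_0$ as a sum of integral terms with the same list of types
as before, the type $\{0\}$ now being carried by the unit $4b_0$. By the rule
above, $v(y_0)=0$.
\end{proof}

\subsection{Non-vanishing}

\begin{lem}\label{lem:nonzero}
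If $\eps$ is transcendental over the prime field, then $\alpha\ne0$ in
$H^{r-1}(k(U_\eps))$.
\end{lem}

\begin{proof}
Let $k_0\subseteq k$ be the algebraic closure of the prime field. We first
find a point of the $k_0$-variety $U_0$ at which $\alpha$ is non-zero, and
then let $\eps$ vary.

Let $V\subseteq U_0$ be defined by $y_3=\cdots=y_{s-1}=0$. By
\eqref{eq:hypersurface}, $V=V_3\times\GG_m^{r-3}$. Here $b_3,\ldots,b_{r-1}$
are the coordinates on the second factor, and $k_0(V_3)$ is the function
field of the quadric surface over $k_0(b_1,b_2)$ defined by
\[
q=\langle1,b_1,b_2,c\rangle .
\]
We have $c=b_1b_2\,F(1,b_1^{-1},b_2^{-1})$, where
\[
F(x_0,x_1,x_2)=x_0^2+x_1^2+x_2^2-2(x_0x_1+x_0x_2+x_1x_2).
\]
So $V_3$ is birational to the fourfold of \cite{HPT1}. As $F$ defines a
smooth conic, the discriminant $F(1,b_1^{-1},b_2^{-1})$ of $q$ is not a
square in $k_0(b_1,b_2)$. Hence $q$ is not similar to $\pf{b_1,b_2}$. The
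symbol $(b_1,b_2)$ is non-zero over $k_0(b_1,b_2)$, and by the subform
theorem it remains non-zero over $k_0(V_3)$. Taking residues of $\alpha|_V$
successively along $b_{r-1}=0,\ldots,b_3=0$ produces this symbol. Therefore
$\alpha\ne0$ in $H^{r-1}(k_0(V))$.

Now suppose that $\alpha=0$ over $k(U_\eps)$. Galois cohomology commutes with
direct limits of fields. So there is a finitely generated
$k_0[\eps]$-subalgebra $C\subseteq k$ such that $\alpha$ vanishes over the
function field of the pullback of our family to $\Spec C$. After localizing
$C$, we may assume that $\Spec C$ is smooth. Choose a closed point in the
generic fiber of $\Spec C\to\AAA^1$. Its residue field $k_1$ is a finite
extension of $k_0(\eps)$, and by Lemma~\ref{lem:generize}, $\alpha$ vanishes
over $k_1(U_\eps)$.

Let $T$ be the normalization of the $\eps$-line in $k_1$. The pullback of the
family to $T$ is a smooth $k_0$-variety with function field $k_1(U_\eps)$.
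Its fiber over any point of $T$ above $\eps=0$ is $U_0$, which contains $V$.
By Lemma~\ref{lem:generize} again, $\alpha\ne0$ over $k_1(U_\eps)$. This
contradiction proves the lemma, and with it Theorem~\ref{thm:symbol}.
\end{proof}

\medskip

\noindent{\em Remark.} Both values of the parameter are needed. For $r\ge4$
and $\eps=0$, nothing forces $b_3,\ldots,b_{r-1}$ to be units, and condition
ii) fails. That value serves only to show that $\alpha$ is non-zero.

\section{Smooth intersections of quadrics}
\label{sec:general}

\subsection{The very general member}

\begin{proof}[Proof of Theorem A]
Any two very general intersections of $r$ quadrics in $\PP^{n+r}$, in the
same characteristic, are base changes of one variety over the algebraic
closure of a purely transcendental extension of the prime field. It is
therefore enough to prove the statement for one of them. We may also assume
that $k$ has infinite transcendence degree over its prime field. Fix a
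transcendental $\eps\in k$.

Suppose first that $n\ge r+1$. Then $s=n-r+2$ satisfies $3\le s\le r$. By
Theorem~\ref{thm:symbol}, the quadrics \eqref{eq:quadrics} satisfy the
hypothesis of Proposition~\ref{prop:specialize}.

If $n\le r$, apply the construction with $r'=n-1\ge3$ quadrics and $s=3$.
Then add $r-r'$ coordinates $z_1,\ldots,z_{r-r'}$ and the quadrics
$b_0z_1,\ldots,b_0z_{r-r'}$. The zero scheme of these $r$ quadrics in
$\PP^{n+r}$ again contains $U_\eps$ as an open subscheme.

In either case, choose quadratic forms $R_i$ over $k$ whose coefficients are
algebraically independent over the subfield generated by $\eps$. The
coefficients of the forms $Q_i+tR_i$ are then algebraically independent over
the prime field. These forms define a very general intersection of quadrics,
which is smooth of dimension $n$. The theorem follows from
Proposition~\ref{prop:specialize}.
\end{proof}

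\subsection{Members containing a linear space}

We first recall when such members are smooth.

\begin{lem}\label{lem:smooth}
Let $\Pi\subseteq\PP^{n+r}$ be a linear space of dimension $l$, with
$2l\le n$. A general intersection of $r$ quadrics containing $\Pi$ is smooth
of dimension $n$.
\end{lem}

\begin{proof}
The quadrics containing $\Pi$ embed the complement of $\Pi$, so Bertini's
theorem gives smoothness there. Along $\Pi$, the Jacobian matrix is a general
$r\times(n+r-l)$ matrix of linear forms. Its rank drops in codimension
$n-l+1>l$, hence nowhere on $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Here $n=2r-2$, and smoothness in both cases follows from
Lemma~\ref{lem:smooth}.

i) Take $s=r$, and use \eqref{eq:hyperplane} to eliminate $a_0$. The quadrics
\eqref{eq:quadrics} contain the coordinate subspace $\Pi\simeq\PP^{r-2}$ on
which all the $b_i$ and $y_l$ vanish. Repeat the proof of Theorem A, choosing
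the $R_i$ among the quadrics containing $\Pi$, with their remaining
coefficients algebraically independent over the subfield generated by $\eps$.
The forms $Q_i+tR_i$ then define a very general intersection containing
$\Pi$, and Proposition~\ref{prop:specialize} applies to it.

ii) This is classical. Choose coordinates $u_1,\ldots,u_r,x_0,\ldots,x_n$ in
which the linear space is $x_0=\cdots=x_n=0$. The equations of $X$ are
\[
\sum_{j=1}^r\ell_{ij}(x)\,u_j+q_i(x)=0\qquad(1\le i\le r),
\]
with $\ell_{ij}$ linear and $q_i$ quadratic. For general $X$, the determinant
of $(\ell_{ij})$ is not identically zero, and where it is non-zero the
equations have a unique solution $u$. Since $X$ is irreducible, the
projection $X\dashrightarrow\PP^n$ is birational.

The smooth intersections of $r$ quadrics in $\PP^{3r-2}$ form an irreducible
family of Fano varieties, of dimension $2r-2$ and index $r-1$. The last
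assertion follows.
\end{proof}

\medskip

\noindent{\em Remark.} Proposition~\ref{prop:specialize} also gives explicit
complex examples. Let $r+1\le n\le2r-2$, and list the coordinates other than
$a_0$ as $z_1,\ldots,z_{n+r+1}$. Put $R_i=\sum_l l^{\,i}z_l^2$ for
$0\le i<r$. By the Vandermonde determinant, the $R_i$ define a smooth
complete intersection. Hence, for any algebraically independent complex
numbers $\eps$ and $t$, the forms $Q_i+tR_i$ define a smooth Fano variety of
dimension $n$ which is not retract rational.

\end{document}
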